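\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\re}{\operatorname{Re}}

\title[Anosov K\"ahler groups \& Uniformisation]{Anosov K\"ahler groups \&
Uniformisation of a threefold which is not a ball quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an aspherical smooth projective threefold whose fundamental group
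is word hyperbolic and embeds into $\PU(5,3)$ as an Anosov subgroup, although
the threefold is not homotopy equivalent to a closed locally symmetric
manifold. It is uniformised by a complex variation of Hodge structure with
Hodge numbers $(1,3,4)$, which we obtain from a hypergeometric system of rank
eight. Along the way we show, in any dimension, that uniformising variations of
type $(1,n,q)$ induce K\"ahler metrics of non-positive sectional curvature, and
we give a criterion for their monodromy to be Anosov.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We begin with the uniformisation theorem of Yau \cite{Yau}, in the language of
Simpson \cite{Sim}.

\begin{thm*}[Yau, Simpson]
Let $X$ be a projective manifold of dimension $n\geq2$ with $K_X$ ample. If the
discriminant of the Higgs bundle $\mathcal O_X\oplus T_X$ satisfies
$\Delta(\mathcal O_X\oplus T_X)\cdot K_X^{n-2}=0$, then $X$ is the quotient of
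the unit ball by a cocompact lattice in $\PU(n,1)$.
\end{thm*}

In this situation $X$ is aspherical, and $\pi_1(X)$ is a word hyperbolic group
with a faithful linear representation which is \emph{Anosov} in the sense of
Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}. One would like to know
whether these properties single out the ball quotients among compact K\"ahler
manifolds.

We are interested in dimension at least three. Aspherical K\"ahler manifolds of
such dimension with hyperbolic fundamental group, other than ball quotients,
were found by Deraux \cite{Der} and Stover--Toledo \cite{StT}. To our
knowledge, no manifold of this kind has been shown to have a linear fundamental
group, let alone an Anosov one.

\subsection{Summary of main results}

We show that such a manifold exists.

\begin{mainthm}\label{thm-A}
There is a smooth projective threefold $X$ with the following properties.
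\begin{enumerate}
\item $X$ carries a K\"ahler metric of non-positive sectional curvature, and
$\pi_1(X)$ is word hyperbolic.
\item There is a faithful Anosov representation $\pi_1(X)\to\PU(5,3)$.
\item $X$ is not homotopy equivalent to a closed locally symmetric manifold.
\end{enumerate}
In particular, $\pi_1(X)$ is linear and residually finite.
\end{mainthm}

The representation comes from a geometric structure. Equip $\C^{n+q+1}$ with a
Hermitian form $\langle\cdot,\cdot\rangle$ having $q+1$ positive and $n$
negative eigenvalues. A \emph{spacelike structure} on a connected complex
manifold $X$ of dimension $n$ consists of a representation
$\rho\colon\pi_1(X)\to\PU(q+1,n)$ and a $\rho$-equivariant holomorphic map
$\Phi\colon\tX\to\mP^{n+q}$ from the universal cover, subject to the following
condition. Each local lift $Z$ of $\Phi$ satisfies $\langle Z,Z\rangle>0$, and
$Z,\partial_1Z,\dots,\partial_nZ$ span a subspace of signature $(1,n)$. Then
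\[
g:=-\partial\bar\partial\log\langle Z,Z\rangle
\]
is a K\"ahler metric on $X$. For $q=0$ this is a complex hyperbolic structure.

\begin{mainthm}\label{thm-B}
Let $(\rho,\Phi)$ be a spacelike structure on a compact complex manifold $X$.
\begin{enumerate}
\item The metric $g$ has non-positive sectional curvature, $\Phi$ is injective,
and $\rho$ is discrete and faithful.
\item Assume that $\Phi$ maps no germ of a complex surface into a smooth
quadric surface. Then $\pi_1(X)$ is word hyperbolic and $\rho$ is Anosov.
\end{enumerate}
\end{mainthm}

No smallness of the second fundamental form is assumed here. On the other hand,
we do not prove that the curvature in Theorem \ref{thm-A} is strictly negative,
and we give no examples of dimension four or more.

\subsection{Previous results}

The first negatively curved compact K\"ahler surface not covered by the ball is
due to Mostow--Siu \cite{MS}. Deraux \cite{Der} gave a threefold, and
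Stover--Toledo \cite{StT} gave branched covers of ball quotients in every
dimension. In the real setting, certain Gromov--Thurston manifolds have Anosov
fundamental group, by work of Kapovich \cite{Kap07} and
Monclair--Schlenker--Tholozan \cite{MST}. These constructions deform along real
totally geodesic hypersurfaces, which ball quotients of dimension at least two
do not possess. For discrete subgroups of $\PU(n,1)$ we refer to \cite{Kap19}.

Over curves, variations of Hodge structure with Anosov monodromy were obtained
by Filip \cite{Fil}, in a relative version that covers hypergeometric examples,
and by Bronstein \cite{Bro}. Theorem \ref{thm-B} is a complex counterpart of
results on real pseudo-hyperbolic spaces: Ishihara's bound for the second
fundamental form of a maximal submanifold \cite{Ish}, the link with Anosov
representations found by Danciger--Gu\'eritaud--Kassel \cite{DGK}, and the
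gradient estimates for horofunctions of Labourie--Toulisse \cite{LT}. The device
of maximising the second fundamental form over unit tangent vectors is due to
Ros \cite{Ros}.

Our differential equations are those of Muirhead \cite{Mui} and Kaneko
\cite{Kan}; see \cite{BO} for their relation to the root system $BC_n$. The
extension of a Schwarz map to orbifold charts follows Deligne--Mostow \cite{DM}.

\subsection{Main techniques and overview}

Section \ref{sec-prelim} states the results that we quote. Theorem \ref{thm-B}
is proved in Section \ref{sec-spacelike}. In Section \ref{sec-system} we study a
hypergeometric system on an orbifold birational to $\mP^3$. Its Schwarz map
defines a Higgs bundle with vanishing discriminant. In Section
\ref{sec-stability} we prove that this bundle is stable for a polarisation which
is merely nef and big. The point is that a general line can be degenerated to a
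special one, on which the system splits into four equations of Gauss. Simpson's
theorem then provides a spacelike structure. Theorem \ref{thm-A} is deduced in
Section \ref{sec-proof}.

\subsection{Notational conventions}

The indefinite form is always $\langle\cdot,\cdot\rangle$, while $(\cdot,\cdot)$
and $|\cdot|$ refer to positive definite metrics. All forms are linear in the
first variable. We identify real tangent vectors with vectors of type $(1,0)$.
For a vector bundle of rank $r$ we put $\Delta=2rc_2-(r-1)c_1^2$. The group of
$j$-th roots of unity is $\mu_j$.

\section{Preliminaries}\label{sec-prelim}

\subsection{Anosov representations}

By \emph{Anosov} we mean Anosov with respect to the stabiliser of a null line.
We use the following form of \cite[Thm.~1.3]{GGKW}.

\begin{thm}\label{thm-GGKW}
Let $\Gamma$ be word hyperbolic and let $\rho\colon\Gamma\to\PU(q+1,n)$ be a
representation. Let $\Xi$ be a continuous equivariant map from $\partial\Gamma$
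to the space of null lines, taking distinct points to non-orthogonal lines.
Assume that whenever $\gamma_j\to\xi$ and $\gamma_j^{-1}\to\eta$, the sequence
$\rho(\gamma_j)$ converges in $\mP(\mathrm{End}\,\C^{n+q+1})$ to the map with
image $\Xi(\xi)$ and kernel $\Xi(\eta)^\perp$. Then $\rho$ is Anosov.
\end{thm}

Indeed, the last assumption implies that $\Xi$ is dynamics preserving and that
the ratio of the first two singular values of $\rho(\gamma)$ tends to infinity.

\subsection{Systems of Hodge bundles}

\begin{thm}[{Simpson \cite[Thm.~1, Prop.~3.4, \S8]{Sim}}]\label{thm-Simpson}
Let a finite group $G$ act on a projective manifold $Y$ of dimension $n$, and
let $A$ be an invariant ample class. Let $\cE=\cE^0\oplus\cE^1\oplus\cE^2$ be a
$G$-equivariant Higgs bundle with
$\theta(\cE^i)\subseteq\cE^{i+1}\otimes\Omega^1_Y$ and
$\Delta(\cE)\cdot A^{n-2}=0$. Assume that every $G$-invariant saturated Higgs
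subsheaf $0\neq\cS\neq\cE$ has smaller $A^{n-1}$-slope than $\cE$. Then $\cE$
has an invariant metric, making the $\cE^i$ orthogonal, for which
$\nabla+\theta+\theta^*$ is projectively flat.
\end{thm}

Here $\nabla$ is the Chern connection. The projectively flat connection
preserves the form which has signs $+,-,+$ on the three summands. The flag
$\cE^0\subseteq\cE^0\oplus\cE^1$ therefore defines a horizontal holomorphic map
from $\widetilde Y$ to a period domain, with differential $\theta$. Horizontal
holomorphic maps to a period domain extend across analytic subsets of
codimension at least two in a manifold \cite[\S9]{GS}.

\subsection{Local formulae for spacelike structures}

At each point $x\in\tX$ a spacelike structure gives an orthogonal decomposition
\begin{equation}\label{eq-dec}
\C^{n+q+1}=L\oplus(L\otimes T_x)\oplus(L\otimes N_x),\qquad L=\Phi(x),
\end{equation}
with signs $+,-,+$. Here $N$ is the holomorphic normal bundle of $\Phi$.
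Reversing the middle sign, we obtain a norm $\|\cdot\|_x$. Let
$\sigma\colon\mathrm{Sym}^2T_X\to N$ be the second fundamental form, which is
holomorphic, and put $\sigma_u=\sigma(u,\cdot)$.

In coordinates adapted to \eqref{eq-dec} we have $Z=(1,z,\varphi(z))$, where
\begin{equation}\label{eq-normal}
\varphi(z)=\tfrac12\sigma(z,z)+\tfrac16\tau(z,z,z)+O(|z|^4),\qquad
\langle Z,Z\rangle=1-|z|^2+|\varphi|^2.
\end{equation}
The last block trivialises $N$, and then $\sigma$ is the Hessian of $\varphi$.
The potential of $g$ and the squared norm of $\nu\in N$ are, respectively,
\begin{gather}
|z|^2+\tfrac12|z|^4-\tfrac14|\sigma(z,z)|^2+O(|z|^5),\label{eq-g}\\
|\nu|^2+|z|^2|\nu|^2+|\sigma_z^*\nu|^2+O(|z|^3).\label{eq-N}
\end{gather}
In particular $\nabla\sigma=\tau$ is totally symmetric.

Let $u,v$ be orthonormal over $\mathbb R$, with $(u,v)=it$. By the Gauss
equation, their real span has sectional curvature
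$K=-1-3t^2+|\sigma(u,v)|^2-\re(\sigma(u,u),\sigma(v,v))$. Put
$w_\pm=(u\pm iv)/\sqrt2$, so that $|w_\pm|^2=1\pm t$. Then
\begin{equation}\label{eq-K}
K=-1-3t^2+\tfrac12|\sigma(w_+,w_+)|^2+\tfrac12|\sigma(w_-,w_-)|^2
-|\sigma(w_+,w_-)|^2.
\end{equation}

\section{Spacelike structures: proof of Theorem \ref{thm-B}}
\label{sec-spacelike}

In this section $(\rho,\Phi)$ is a spacelike structure on a compact manifold
$X$, and $\Gamma=\pi_1(X)$.

\subsection{Curvature and flat planes}

\begin{lem}\label{lem-sigma}
Every unit vector $w$ satisfies $|\sigma(w,w)|\leq1$. If equality holds, then
$\tau(w,w,w)=0$, and every unit vector $e\perp w$ satisfies
\begin{equation}\label{eq-max}
\sigma(w,e)\perp\sigma(w,w),\qquad|\sigma(w,e)|^2\leq\tfrac12.
\end{equation}
\end{lem}

\begin{proof}
Let $S$ be the maximum of $|\sigma(w,w)|^2$ on the unit tangent bundle. Let $w$
be any vector attaining it, and put $\nu=\sigma(w,w)$. At the point $z=sw$, the
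constant vector field $w$ has squared length $1+(2-S)|s|^2+O(|s|^3)$ by
\eqref{eq-g}. By \eqref{eq-N}, the mean of $|\sigma(w,w)|^2$ over $\arg s$ is
\[
S+\big(|\tau(w,w,w)|^2+S+|\sigma_w^*\nu|^2\big)|s|^2+O(|s|^3).
\]
Since $|\sigma_w^*\nu|\geq S$, maximality gives
$|\tau(w,w,w)|^2\leq3S(1-S)$. This proves the first two assertions.

For \eqref{eq-max}, expand $|\sigma(w+se,w+se)|^2\leq(1+|s|^2)^2$. The linear
term must vanish, and the mean of the quadratic term is
$4|\sigma(w,e)|^2|s|^2$.
\end{proof}

Inserting the lemma into \eqref{eq-K}, we find
$K\leq-2t^2-|\sigma(w_+,w_-)|^2\leq0$. Moreover, $K=0$ forces
\begin{equation}\label{eq-flat}
t=0,\qquad\sigma(w_+,w_-)=0,\qquad|\sigma(w_\pm,w_\pm)|=1.
\end{equation}

\begin{prop}\label{prop-flat}
If $\tX$ contains a totally geodesic Euclidean plane $P$, then $\Phi$ maps some
germ of a complex surface into a smooth quadric surface.
\end{prop}

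\begin{proof}
Choose a parallel orthonormal frame $u,v$ of $P$. By \eqref{eq-flat}, the fields
$w_\pm$ are orthonormal, and $\nu_\pm:=\sigma(w_\pm,w_\pm)$ are unit vectors.
Differentiating $\sigma(w_+,w_-)=0$ along $P$ gives $\tau(w_\pm,w_+,w_-)=0$. By
Lemma \ref{lem-sigma}, $\tau$ thus vanishes on the complex span of $w_+,w_-$. So
$\nu_\pm$ are parallel along $P$, and the curvature of $N$ on $u\wedge v$
annihilates $\nu_+$.

Up to a constant, this curvature is the difference of the curvatures on
$w_+\wedge\bar w_+$ and $w_-\wedge\bar w_-$. Hence \eqref{eq-N} yields
$|\sigma^*_{w_+}\nu_+|=|\sigma^*_{w_-}\nu_+|$. With $c=|(\nu_+,\nu_-)|$, we
obtain from \eqref{eq-max} that
\[
1=|\sigma^*_{w_+}\nu_+|^2=|\sigma^*_{w_-}\nu_+|^2\leq c^2+\tfrac12(1-c^2).
\]
Therefore $c=1$. Write $\nu=\nu_+$ and $\nu_-=\kappa\nu$, with $\kappa$ a
constant of modulus one.

As $t=0$, the line bundle $L$ is flat along $P$. Use a parallel unit section $Z$
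to regard $w_\pm$ and $\nu$ as vectors in $\C^{n+q+1}$. By \eqref{eq-max}, their
derivatives in the direction $\alpha w_++\bar\alpha w_-\in TP$ are
\begin{align*}
dZ&=\alpha w_++\bar\alpha w_-,& dw_+&=\bar\alpha Z+\alpha\nu,\\
d\nu&=\bar\alpha w_++\alpha\bar\kappa w_-,& dw_-&=\alpha Z+\bar\alpha\kappa\nu.
\end{align*}
Thus the span $V$ of these four vectors is constant, and so is the
non-degenerate tensor $2Z\nu-w_+^2-\bar\kappa w_-^2\in\mathrm{Sym}^2V$. The
vector $Z$ is isotropic for the inverse quadratic form. Consequently $\Phi(P)$
is a totally real surface in a smooth quadric $Q\subseteq\mP(V)$. Local
holomorphic equations for the image of $\Phi$ vanish on $\Phi(P)$, hence on an
open subset of $Q$.
\end{proof}

\subsection{A substitute for the distance function}

From now on $Z(x)$ denotes any unit vector in $\Phi(x)$. For $v\in\C^{n+q+1}$
put $f_v(x)=|\langle Z(x),v\rangle|$, and write $v=v_0+v_1+v_2$ according to
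\eqref{eq-dec}. Wherever $f_v\neq0$, formula \eqref{eq-normal} shows that the
gradient $\nabla f_v$ is $v_1$ up to a phase. Also,
\begin{equation}\label{eq-f}
\langle v,v\rangle=f_v^2-|v_1|^2+|v_2|^2,\qquad
\|v\|_x^2=\langle v,v\rangle+2|v_1|^2.
\end{equation}
The function $f(x,y):=f_{Z(y)}(x)$ is symmetric and $\Gamma$-invariant.

\begin{lem}\label{lem-f}
For all $x,y\in\tX$ the following hold.
\begin{enumerate}
\item $f(x,y)\geq\cosh d(x,y)$.
\item $\log f(\cdot,y)$ is $2$-Lipschitz, and $f(x,y)\leq\|Z(y)\|_x\leq3f(x,y)$.
\item There is a quasi-geodesic from $y$ to $x$, with universal constants, along
which $f(\cdot,y)$ increases.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v=Z(y)$ and $f=f_v$. Then $f$ has a non-degenerate local minimum at $y$,
with value $1$. On $\{f>1\}$ the function $r=\operatorname{arcosh}f$ satisfies
$|\nabla r|\geq1$ by \eqref{eq-f}. So the flow of $\nabla r/|\nabla r|^2$ has
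speed at most one and exists for all positive times.

Take a small ball around $y$ bounded by a level set of $r$, together with the
forward orbits of its boundary. This set is open. It is also closed, because $r$
is proper on it. Hence it is all of $\tX$. So every point is joined to $y$ by a
gradient line of length at most $r$, which proves (1).

Let $h=\log f$ and $p=|\nabla h|=|v_1|/f$, and let $e$ be the unit vector in the
direction of $\nabla h$. Expanding $h$ by \eqref{eq-normal}, we see that the
derivative of $p$ in the direction $e$ is
\[
\operatorname{Hess}h(e,e)\leq1-p^2+|\sigma(e,e)|\,|v_2|/f\leq1-p^2+p.
\]
Here we used Lemma \ref{lem-sigma}, and $|v_2|\leq|v_1|$, which follows from
$f\geq1$. The right hand side is negative for $p\geq2$, and $p(y)=0$. Thus
$p\leq2$ everywhere, and (2) follows from \eqref{eq-f}.

Finally $p\geq\tanh r$. So after an initial segment of length at most one, the
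$2$-Lipschitz function $h$ grows at rate at least $\tanh1$ along each gradient
line. This gives (3).
\end{proof}

By (1), $\Phi$ is injective and $\rho$ is discrete and faithful. This completes
the proof of Theorem \ref{thm-B}(1).

\subsection{The boundary map}

Assume now the hypothesis of Theorem \ref{thm-B}(2). A cocompact Hadamard
manifold without flat planes is Gromov hyperbolic \cite[III.H.1.5]{BH}. So
$\Gamma$ is word hyperbolic by Proposition \ref{prop-flat}.

Fix $o\in\tX$. We call $v\neq0$ a \emph{limit vector at} $\xi\in\partial\tX$ if
$v=\lim c_jZ(y_j)$ for some $c_j\in\C$ and $y_j\to\xi$. By Lemma \ref{lem-f},
such a vector is null, $f_v$ has no zeros, and $h_v:=\log f_v$ is $2$-Lipschitz.
Lemma \ref{lem-f}(3) and the Morse lemma give a constant $C_0$ with
\[
\log f(x,y)-\log f(o,y)\geq-2\,d(o,[x,y])-C_0.
\]
Letting $y$ tend to $\xi$, we conclude that
\begin{equation}\label{eq-horo}
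h_v(x_j)\to-\infty\quad\Longrightarrow\quad x_j\to\xi.
\end{equation}

\begin{lem}\label{lem-isotropic}
Let $v$ be a limit vector at $\xi$, and let $v'$ be a null vector orthogonal to
$v$. Consider the holomorphic function
$\phi=\langle Z,v'\rangle/\langle Z,v\rangle$ on $\tX$.
\begin{enumerate}
\item If $v'$ is a limit vector at $\xi'$, then $\xi'=\xi$.
\item If $\phi$ is bounded, then $v'\in\C v$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that $h_v$ has gradient of length at least one along the fibres of
$\phi$. If $v'\in\C v$, then $\phi$ is constant and this follows from
\eqref{eq-f}.

Otherwise, fix $x$ and put $w=v'-\overline{\phi(x)}v$. This is a non-zero null
vector with $w_0=0$, so $|w_1|=|w_2|\neq0$. Hence $d\phi\neq0$ at $x$, with
kernel $w_1^\perp$. From $\langle v,w\rangle=0$ we get
$|(v_1,w_1)|\leq|v_2||w_1|$. So the projection of $v_1$ to $w_1^\perp$ has
squared length at least $|v_1|^2-|v_2|^2=f_v^2$, as claimed.

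Consequently each $x\in\tX$ is the origin of a ray $c_x$ of speed at most one on
which $\phi$ is constant and $h_v$ decreases at unit rate. As $h_v$ is
$2$-Lipschitz, these rays are uniform quasi-geodesics. They converge to $\xi$ by
\eqref{eq-horo}. In case (1), $h_{v'}=h_v+\log|\phi|$ also tends to $-\infty$
along them, so $\xi'=\xi$.

For (2), hyperbolicity gives $R$ such that each ray $c_x$ meets the closed ball
of radius $R$ about $c_o(s)$ for all sufficiently large $s$. Move the points
$c_o(s)$ into a compact set by elements of $\Gamma$, and apply Montel's theorem
to the translates of $\phi$. We obtain a holomorphic function $\phi_\infty$ on
$\tX$ with $|\phi_\infty|\leq\sup|\phi|$ which takes every value of $\phi$ on
one fixed compact set. By the maximum principle $\phi_\infty$ is constant, and
hence so is $\phi$. We saw that $d\phi\neq0$ unless $v'\in\C v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}(2)]
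Let $\gamma_j\in\Gamma$ with $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$. Let
$g_j\in\mathrm U(q+1,n)$ lift $\rho(\gamma_j)$. Then $\|g_j\|\to\infty$, and we
pass to a subsequence for which $g_j/\|g_j\|$ has a limit $g_\infty$.

\medskip
\emph{Step 1: The image of $g_\infty$ is spanned by a limit vector at $\xi$, and
its kernel is the orthogonal of a limit vector at $\eta$.}

The images of $g_\infty$ and of its adjoint $\lim g_j^{-1}/\|g_j\|$ are totally
isotropic. Call the second one $I$, so that $\ker g_\infty=I^\perp$. The
orthogonal of $L\otimes T_o$ is positive definite, so it meets $I$ trivially.
Hence $I^\perp+L\otimes T_o$ is the whole space. It follows that the vectors
$g_\infty Z(y)$, $y\in\tX$, span the image of $g_\infty$.

Put $v=g_\infty Z(o)$ and $v'=g_\infty Z(y)$. Lemma \ref{lem-f}(2) gives
\[
\|v'\|_o\leq3e^{2d(o,y)}\|v\|_o,\qquad f_{v'}\leq e^{2d(o,y)}f_v.
\]
By the first inequality $v\neq0$, so $v$ is a limit vector at $\xi$. By the
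second one and Lemma \ref{lem-isotropic}(2), $v'\in\C v$. The same argument for
$\gamma_j^{-1}$ describes $I$.

\medskip
\emph{Step 2: All limit vectors at a given point $\xi$ are proportional.}

Choose $\gamma_j$ with $\gamma_jo$ at bounded distance from the geodesic ray
$[o,\xi)$. Then we may assume that $\gamma_j^{-1}\xi\to\xi_1\neq\eta$. Let
$\ell$ be a line spanned by a limit vector at $\xi$. A subsequence of
$g_j^{-1}\ell$ converges to a line spanned by a limit vector at $\xi_1$. By
Lemma \ref{lem-isotropic}(1), that line is not in $\ker g_\infty$. Thus
$\ell=g_j(g_j^{-1}\ell)$ is the image of $g_\infty$.

\medskip
By Step 2, $\Phi$ extends continuously to an equivariant map $\Xi$ on
$\partial\tX=\partial\Gamma$. Step 1 and Lemma \ref{lem-isotropic}(1) verify the
assumptions of Theorem \ref{thm-GGKW}.
\end{proof}

\section{A hypergeometric system on an orbifold}\label{sec-system}

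\subsection{The orbifold}

Blow up $(\mP^1)^3$ at the points $(c,c,c)$ for $c\in\{0,1,\infty\}$, and let
$B$ be the quotient by the symmetric group $S_3$. There is a birational morphism
$B\to\mathrm{Sym}^3\mP^1=\mP^3$. We attach an \emph{order} to seven divisors on
$B$:
\begin{itemize}
\item order $3$ to the divisor $D$ given by $x_1=x_2$;
\item order $4$ to the divisors $H_c$ given by $x_1=c$;
\item order $12$ to the exceptional divisors $E_c$.
\end{itemize}
Let $U\subseteq B$ be their complement. Let $\Pi$ be the quotient of $\pi_1(U)$
obtained by killing the corresponding powers of the meridians.

A \emph{chart} is a finite map from a simply connected domain $W\subseteq\C^3$
onto an open subset of $B$, \'etale over $U$ and ramified to the given order
along each divisor. The fundamental group of the preimage of $U$ in $W$ is
normally generated by meridians. So a chart is a Galois cover, with group $G_W$,
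say.

Every point of $B$ has a chart. Away from the $E_c$ we take a product, with one
factor for each cluster of equal coordinates. The non-trivial factors are the
following, up to the symmetries permuting $0,1,\infty$.
\begin{enumerate}
\item One coordinate at $0$: put $x_1=\zeta^4$.
\item Two equal coordinates outside $\{0,1,\infty\}$: put $(x_1-x_2)^2=\zeta^3$.
\item Three equal coordinates outside $\{0,1,\infty\}$: subtract their mean, and
equate the second and third symmetric functions with Klein's tetrahedral forms
of degrees $4$ and $6$. The discriminant becomes the cube of a quartic.
\item Two coordinates at $0$: put $x_1+x_2=f_{12}$ and $x_1x_2=f_6^4$, where
Klein's octahedral forms are scaled so that $f_{12}^2-4f_6^4=f_8^3$.
\end{enumerate}
The groups in (3) and (4) are the reflection groups
$G_4,G_{10}\subseteq\mathrm{GL}_2(\C)$ of \cite{ShT}. Their projective images
are $A_4$ and $S_4$. The group $G_{10}$ has centre $\mu_{12}$ and is generated
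by a reflection of order $4$ and one of order $3$.

At a point $[v]\in E_0$, let $S_v\subseteq S_3$ be the stabiliser of the vector
$v$. Choose an $S_v$-invariant linear form $\ell$ with $\ell(v)=1$. Put
$\ell=\zeta^{12}$ and use (1)--(4) on the slice $\{\ell=1\}/S_v$. This gives a
chart, since the remaining quotient by $S_3$ is \'etale in codimension one near
the point.

A normal subgroup $\Gamma\subseteq\Pi$ of finite index defines a normal
projective cover $X_\Gamma\to B$ with group $G=\Pi/\Gamma$. Locally
\begin{equation}\label{eq-local}
X_\Gamma=W/\ker(G_W\to G).
\end{equation}
If all these kernels are trivial, then $X_\Gamma$ is smooth with fundamental
group $\Gamma$.

\subsection{The system}

Fix
\[
m=\tfrac14,\qquad k=\tfrac16,\qquad a=\tfrac7{24},\qquad b=\tfrac{13}{24},
\]
so that $b-a=m$ and $a+b=1-2m+2k$. Put $p_i=x_i(x_i-1)$ and
\[
M_i=p_i\partial_i^2+(1-m)(2x_i-1)\partial_i,\qquad
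T_{ij}=\frac{p_i\partial_i-p_j\partial_j}{x_i-x_j}.
\]
We consider the equations
\begin{equation}\label{eq-system}
L_iF=0\quad(i=1,2,3),\qquad L_i:=M_i+k\sum_{j\neq i}T_{ij}+ab.
\end{equation}

The following lemma is standard, cf.\ \cite{Kan,HNTT}. For
$I\subseteq\{1,2,3\}$ we write $\partial_I=\prod_{i\in I}\partial_i$, and
likewise for other commuting vector fields.

\begin{lem}\label{lem-rank}
The solutions of \eqref{eq-system} form a local system of rank eight on $U$. The
values $\partial_IF$ at a point can be prescribed freely.
\end{lem}

\begin{proof}
Let $c_{12}=1-(p_1+p_2)/(x_1-x_2)^2$. Comparing coefficients, one finds
\begin{align*}
[M_1-M_2,T_{12}]&=c_{12}(M_1-M_2),\\
[T_{13}-T_{23},T_{12}]+[T_{13},T_{23}]&=c_{12}(T_{13}-T_{23}).
\end{align*}
Each coefficient of the second identity expresses that the second divided
difference of $x(x-1)$ is $1$. Hence $[L_1,L_2]=kc_{12}(L_1-L_2)$, and similarly
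for the other pairs.

The symbols $p_i\xi_i^2$ form a regular sequence, and we have just lifted its
Koszul relations. So the $\mathcal D$-module defined by the $L_i$ is free over
$\mathcal O$, with basis $\partial_I$. Being symmetric, it descends to $U$.
\end{proof}

Let $\bF$ be the vector formed by a basis of solutions. We call $\Psi=[\bF]$ the
\emph{Schwarz map}, and denote its monodromy by
$\rho_0\colon\pi_1(U)\to\mathrm{PGL}_8(\C)$. By Lemma \ref{lem-rank}, $\Psi$ is
an immersion over $U$. Modulo $\bF$ and its first derivatives, the
$\partial_i^2\bF$ vanish, while the three mixed derivatives are independent. So
over $U$ the second fundamental form of $\Psi$ satisfies
\begin{equation}\label{eq-asym}
\sigma(u,u)=0\quad\Longleftrightarrow\quad
u\in\C\partial_1\cup\C\partial_2\cup\C\partial_3.
\end{equation}

In terms of $\vartheta_i=x_i\partial_i$ we have
\begin{multline}\label{eq-euler}
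-x_iL_i=\vartheta_i(\vartheta_i-m)-x_i(\vartheta_i+a)(\vartheta_i+b)\\
+k\sum_{j\neq i}\frac{x_i(1-x_j)}{x_i-x_j}(\vartheta_i-\vartheta_j).
\end{multline}
If $F$ is a solution, then so is $F(1-x)$ by \eqref{eq-system}, and so is
$(x_1x_2x_3)^{-a}F(1/x)$ by \eqref{eq-euler}. Thus the points $0,1,\infty$ play
the same role for $\Psi$.

\subsection{The Schwarz map in codimension one}

We use the following form of the method of Frobenius \cite{YT}. Consider a flat
connection with logarithmic poles along coordinate hyperplanes $y_i=0$. Assume
that the residues $R_i$ at the origin are diagonalisable, and that no two
eigenvalues of any $R_i$ differ by a non-zero integer. Then there is a
fundamental matrix $A(y)\prod y_i^{R_i}$ with $A$ holomorphic and $A(0)=1$.

\begin{prop}\label{prop-codim1}
The representation $\rho_0$ factors through $\Pi$. On each chart, $\Psi$ is
meromorphic, and it is a holomorphic immersion outside a subset of codimension
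at least two. On charts avoiding $H_\infty$ and the $E_c$, the vector $\bF$ is
holomorphic.
\end{prop}

\begin{proof}
By the extension theorems of Hartogs and Levi, and by symmetry, it suffices to
look at general points of $H_0$, $E_0$ and $D$.

\medskip
\emph{Step 1: The divisors $H_0$ and $E_0$.}

Use the coordinates $y=(x_1/x_2,\,x_2/x_3,\,x_3)$, in which $H_0=\{y_1=0\}$ and
$E_0=\{y_3=0\}$. The coefficients in \eqref{eq-euler} are holomorphic at $y=0$.
So the vector $(\vartheta_IF)_I$ satisfies a logarithmic system there. Its
residues are multiplication operators on the quotient of
$\C[\lambda_1,\lambda_2,\lambda_3]$ by
\[
\lambda_i(\lambda_i-m)+k\sum_{j<i}(\lambda_i-\lambda_j),\qquad i=1,2,3.
\]
These polynomials have eight distinct common zeros, indexed by
$\varepsilon\in\{0,1\}^3$. Let $u_i$ and $d_i$ count the indices $j<i$ with
$\varepsilon_j=1$ and $\varepsilon_j=0$, respectively. Then $\lambda_i=-u_ik$ if
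$\varepsilon_i=0$, and $\lambda_i=m-d_ik$ if $\varepsilon_i=1$.

Writing $x^\lambda=y^e$, we obtain a basis of solutions
$F_\varepsilon=y^e\cdot(\text{unit})$ with the following exponents.
\[
\begin{array}{c|rrrrrrrr}
\varepsilon&000&001&010&100&011&101&110&111\\ \hline
12e_1&0&0&0&3&0&3&3&3\\
12e_2&0&0&1&1&1&1&6&6\\
12e_3&0&-1&-1&-1&2&2&2&9
\end{array}
\]
For small $y_2\neq0$, all $F_\varepsilon/F_{001}$ are holomorphic in the chart
coordinates $\zeta_1=y_1^{1/4}$, $y_2$ and $\zeta_3=y_3^{1/12}$. Up to units,
the quotients for $\varepsilon=100$, $010$ and $000$ are $\zeta_1y_2^{1/12}$,
$y_2^{1/12}$ and $\zeta_3$. Hence $\Psi$ is an immersion at general points of
both divisors.

\medskip
\emph{Step 2: The monodromy around $D$.}

We reduce to rank one, as in \cite{HO}. The system is logarithmic along
$y_2y_3=0$, near $y_2=y_3=0$, for every $y_1\neq0,1$. So the $F_\varepsilon$
continue analytically in $y_1$ with the same exponents $e_2,e_3$. Their leading
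terms are $x_3^{\lambda_3}\psi(x_1,x_2)$, where $\psi$ is homogeneous of degree
$e_2$ and
\begin{equation}\label{eq-rank-one}
\vartheta_i(\vartheta_i-m)\psi
+\frac{kx_i}{x_i-x_j}(\vartheta_i-\vartheta_j)\psi=0,\qquad\{i,j\}=\{1,2\}.
\end{equation}
The half twist exchanging $x_1$ and $x_2$ preserves the span of the
$F_\varepsilon$ with given $(e_2,e_3)$. It acts on this span as it does on the
leading terms.

For $e_2=0$ and $e_2=\frac12$ we have $\psi=1$ and $\psi=(x_1x_2)^m$, which are
invariant. For $e_2=\frac1{12}$, the system \eqref{eq-rank-one} is a second
order equation in $y_1$, with exponents $0$ and $1-2k=\frac23$ at $y_1=1$. It
has solutions $\psi_0$ and $(x_1-x_2)^{2/3}\psi_1$, where $\psi_0,\psi_1$ are
holomorphic and non-zero on the diagonal. They are unique up to scalars, so
$\psi_0$ and $\psi_1$ are symmetric. Thus the meridian of $D$ acts
diagonalisably, with eigenvalues $1$ and $e^{2\pi i/3}$.

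\medskip
\emph{Step 3: The divisor $D$.}

Put $\delta=x_1-x_2$. By \eqref{eq-system}, the vector
$(\delta^{|I|}\partial_IF)_I$ satisfies a first order system with at most simple
poles along $\delta=0$. So solutions have moderate growth. An eigenvector of the
half twist is therefore $\delta^s$ times a holomorphic symmetric function which
is not divisible by $\delta$. The most singular term of $L_1F=0$ gives
$s(s-1)+2ks=0$, so $s\in\{0,\frac23\}$.

Hence $\bF$ is holomorphic in $\zeta=\delta^{2/3}$, and some solution vanishes
to first order in $\zeta$. On $\zeta=0$, the solutions $F_{000}$, $F_{001}$ and
$F_{110}$ have leading terms $1$, $x_3^{-1/12}$ and $x_1^{1/2}x_3^{-1/3}$, whose
ratios are independent. So $\Psi$ is an immersion at a general point of $D$.
\end{proof}

\subsection{The Schwarz map along a line}

Let $C=H_0\cap H_1$ be the curve of points $(x,0,1)$. It avoids the $E_c$, and
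it is a line in $\mP^3$. Near a point with $x\neq0,1,\infty$, each solution can
be written as
\[
F=\sum_{\alpha,\beta\in\{0,1\}}x_2^{\alpha/4}(1-x_3)^{\beta/4}F^{\alpha\beta}
\]
with $F^{\alpha\beta}$ holomorphic, by Step 1 above. The equation $L_1F=0$ shows
that $\varphi=F^{\alpha\beta}|_C$ satisfies
\begin{equation}\label{eq-gauss}
x(x-1)\varphi''+(1-m+k)(2x-1)\varphi'
+\Big(ab+\frac{\alpha km}{x}-\frac{\beta km}{x-1}\Big)\varphi=0.
\end{equation}

The four functions $F^{\alpha\beta}|_C$ determine $F$. Indeed, in the frame
$\prod_{i\in I}(p_i\partial_i)F$ the system is logarithmic along $x_2=0$ and
$x_3=1$, with residues annihilated by $\lambda(\lambda-m)$. The leading
coefficients of a solution in this frame are combinations of the four functions
and their derivatives. Counting dimensions, we have identified the solutions of
\eqref{eq-system} with the direct sum of the four solution spaces of
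\eqref{eq-gauss}.

The exponents of \eqref{eq-gauss} at $0$ are $0,\frac1{12}$ if $\alpha=0$, and
$-\frac16,\frac14$ if $\alpha=1$. Those at $1$ depend in the same way on
$\beta$, and those at $\infty$ are $a,b$. The exponent differences are as
follows.
\begin{equation}\label{eq-angles}
\begin{array}{c|ccc|c}
\alpha\beta&0&1&\infty&\text{sum }s_{\alpha\beta}\\ \hline
00&1/12&1/12&1/4&5/12\\
10&5/12&1/12&1/4&3/4\\
01&1/12&5/12&1/4&3/4\\
11&5/12&5/12&1/4&13/12
\end{array}
\end{equation}
By Schwarz's theorem, a ratio of two solutions maps the upper half plane onto a
triangle whose angles are $\pi$ times these numbers. The first three triangles
are hyperbolic. The last one is spherical, so its projective monodromy is
unitary and irreducible.

\begin{lem}\label{lem-line}
On charts, $\Psi$ is a holomorphic immersion at every point over $C$.
\end{lem}

\begin{proof}
Let $x\neq0,1,\infty$. The restriction $\bF|_C$ consists of two independent
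solutions of the equation with $\alpha\beta=00$. The derivatives of $\bF$ with
respect to $x_2^{1/4}$ and $(1-x_3)^{1/4}$ consist of two independent solutions
of the equations $10$ and $01$. These three vectors lie in different summands,
and the assertion follows. At $x=\infty$ the same argument applies to
$x_1^a\bF$, in the coordinate $x_1^{-1/4}$.

At $x=0$ the chart is a neighbourhood of the origin in $\C^2\oplus\C$, with
group $G_{10}\times\mu_4$. On a line over $C$ we have $x=\zeta^{12}$. The
equations $00$ and $01$ have exponents $0$ and $1$ in $\zeta$. So
$\bF(0)\neq0$, and $d\Psi$ vanishes on neither summand of $\C^2\oplus\C$. Its
kernel is a subrepresentation, so it is zero. The point $x=1$ is symmetric.
\end{proof}

\section{Stability and uniformisation}\label{sec-stability}

This section is devoted to the following result.

\begin{thm}\label{thm-unif}
For a suitable $\Gamma\subseteq\Pi$, all kernels in \eqref{eq-local} are
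trivial, and $X_\Gamma$ carries a spacelike structure
$\Phi\colon\tX_\Gamma\to\mP^7$. The map $\Phi$ is equivariant for a
representation of the whole group $\Pi$ in $\PU(5,3)$. Over $U$, its second
fundamental form satisfies \eqref{eq-asym}.
\end{thm}

\subsection{The Higgs bundle}

By Selberg's lemma, $\rho_0(\Pi)$ has a torsion-free normal subgroup of finite
index. Let $\Gamma$ be its preimage, and put $X=X_\Gamma$ and $G=\Pi/\Gamma$.
The kernels in \eqref{eq-local} are killed by $\rho_0$. So $\rho_0$ defines a
flat $\mP^7$-bundle on $X$, of which $\Psi$ is a meromorphic section.

Let $X^*\subseteq X$ be the image of those points of charts at which $\Psi$ is a
holomorphic immersion. The kernels in \eqref{eq-local} act freely there, so
$X^*$ is smooth. By Proposition \ref{prop-codim1} and Lemma \ref{lem-line}, the
complement of $X^*$ has codimension at least two, and $X^*$ contains the
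preimage of $C$. At points over $C$ the kernels are trivial.

Choose a $G$-equivariant projective resolution $Y\to X$, which is an isomorphism
over $X^*$, such that $\Psi$ and its embedded tangent space define a holomorphic
section of the flat flag bundle. The flat bundle is then $\mP(\cV)$ for a vector
bundle $\cV$ of rank eight on $Y$. We normalise $\cV$ so that the line given by
$\Psi$ is $\mathcal O_Y$. We obtain $G$-equivariant subbundles
$\mathcal O_Y\subseteq\cV^1\subseteq\cV$ with $\operatorname{rk}\cV^1=4$.
Differentiation makes
\[
\cE:=\mathcal O_Y\oplus(\cV^1/\mathcal O_Y)\oplus(\cV/\cV^1)
=:\cE^0\oplus\cE^1\oplus\cE^2
\]
a graded Higgs bundle. Over $X^*$, the first component of $\theta$ identifies
$\cE^1$ with the tangent bundle, and the second one is the second fundamental
form of $\Psi$. As $\mathrm{End}\,\cV$ is flat, $\Delta(\cE)=\Delta(\cV)$
vanishes in rational cohomology.

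Let $\pi\colon Y\to\mP^3$ be the natural morphism, and let $C'$ be an
irreducible component of $\pi^{-1}(C)$. It is a component of the fixed locus of
a subgroup $\mu_4\times\mu_4$, hence smooth. The restriction $\cV|_{C'}$ is the
sum of four eigenbundles $\cV_{\alpha\beta}$, corresponding to
\eqref{eq-gauss}. They are projectively flat, with the same slope $\mu$ as
$\cV|_{C'}$. Evaluation of solutions defines line subbundles
$L_{\alpha\beta}\subseteq\cV_{\alpha\beta}$. The proof of Lemma \ref{lem-line}
shows that
\begin{equation}\label{eq-filtration}
\mathcal O_{C'}=L_{00},\qquad\cV^1|_{C'}=\cV_{00}\oplus L_{10}\oplus L_{01}.
\end{equation}

For $\alpha\beta\neq11$, the line bundle
$\mathrm{Hom}(L_{\alpha\beta},\cV_{\alpha\beta}/L_{\alpha\beta})$ is pulled back
from the tangent bundle of the disc by the triangle map. Computing hyperbolic
areas, we find
\begin{equation}\label{eq-degree}
\deg L_{\alpha\beta}-\mu=\tfrac12\deg(C'/C)\,(1-s_{\alpha\beta})>0.
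\end{equation}

\begin{lem}\label{lem-curve}
The restriction $\cE|_{C'}$ is the sum of four Higgs bundles $\cE_{\alpha\beta}$
of slope $\mu$. They remain semistable after any finite pull back. None of them
has a Higgs line subbundle of slope $\mu$ which is invariant under the
stabiliser of $C'$.
\end{lem}

\begin{proof}
For $\alpha\beta\neq11$ we have
$\cE_{\alpha\beta}=L_{\alpha\beta}\oplus(\cV_{\alpha\beta}/L_{\alpha\beta})$ by
\eqref{eq-filtration}, with non-zero Higgs field along $C'$. On any finite
cover, the only Higgs line subbundle is the second summand, and
\eqref{eq-degree} applies.

The remaining bundle $\cE_{11}=\cV_{11}$ is projectively unitary flat. So its
pull backs are semistable, and a line subbundle of slope $\mu$ is parallel. An
invariant one would contradict the irreducibility of the monodromy of
\eqref{eq-gauss}.
\end{proof}

\subsection{Stability}

Let $H=\pi^*\mathcal O(1)$. This class is nef and big, and $H^2$ is a positive
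multiple of the sum of the $G$-translates of $C'$.

\begin{prop}\label{prop-stable}
Every $G$-invariant saturated Higgs subsheaf $0\neq\cS\neq\cE$ has smaller
$H^2$-slope than $\cE$.
\end{prop}

\begin{proof}
Suppose that $\cS\neq0$ has slope at least that of $\cE$. We will show that
$\cS=\cE$.

\medskip
\emph{Step 1: $\cS$ is a subbundle along $\pi^{-1}(C)$.}

The locus where $\cS$ is not a subbundle is the zero set of
$\det\cS\to\bigwedge^{\operatorname{rk}\cS}\cE$, which has codimension at least
two. Assume that it contains a point $y$ over $C$. In a general plane containing
$C$, consider the pencil of lines through $\pi(y)$. Restrict it to a small disc
around the member $C$, so that $\pi$ is finite over all its lines.

Pull this family back to $Y$ and resolve. We obtain a smooth surface $\Sigma$,
proper over the disc, with a map to $Y$. After further blow ups, the pull back
of $\cS$ saturates to a subbundle $\cS'\subseteq\cE_\Sigma$. It is invariant
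under the pull back of $\theta$.

A general fibre of $\Sigma$ represents $H^2$ and contains a point over $y$. At
that point $\det\cS\to\det\cS'$ vanishes. So on a general fibre the slope of
$\cS'$ is strictly larger than that of $\cE_\Sigma$. The same must hold on some
component of the special fibre. But such a component is either contracted in
$Y$, in which case $\cE_\Sigma$ is trivial on it, or finite over a translate of
$C'$, in which case Lemma \ref{lem-curve} applies. This is a contradiction.

\medskip
\emph{Step 2: Conclusion.}

By Step 1 and $G$-invariance, $\cS|_{C'}$ is a Higgs subbundle of slope at least
$\mu$. It decomposes under $\mu_4\times\mu_4$. By Lemma \ref{lem-curve}, it is
the sum of some of the $\cE_{\alpha\beta}$.

Let $y\in C'$ lie over $x=0$. Its stabiliser is $G_{10}\times\mu_4$, so $G_{10}$
preserves $(\cE_{0\beta}\oplus\cE_{1\beta})_y$. Suppose that $\cS|_{C'}$
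contains exactly one of these two summands, say $\cE_{\alpha\beta}$. Then
$G_{10}$ preserves $(\cE_{\alpha\beta})_y$. The reflection of order $4$ fixing
$C'$ acts on it as a scalar, so the projective image of $G_{10}$ has order
dividing $3$. However, the centre $\mu_{12}$ acts projectively by the local
monodromy of \eqref{eq-gauss} at $0$. This has order $12$ by \eqref{eq-angles},
a contradiction.

So $\cS|_{C'}$ contains $\cE_{0\beta}$ if and only if it contains
$\cE_{1\beta}$. Arguing at $x=1$, we get the same for $\cE_{\alpha0}$ and
$\cE_{\alpha1}$. Hence $\cS$ has rank eight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unif}]
Let $A$ be a $G$-invariant ample class on $Y$. The $H^2$-slopes of subsheaves of
$\cE$ form a discrete set, and their slopes for $H\cdot A$ and $A^2$ are bounded
above. Thus Proposition \ref{prop-stable} remains true for the ample class
$H+\epsilon A$ when $\epsilon>0$ is small, and Theorem \ref{thm-Simpson}
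applies.

Restricting over $U$ and using $G$-invariance, we obtain a representation
$\rho\colon\pi_1(U)\to\PU(5,3)$ and an equivariant period map. The
representation factors through $\Pi$, as the period map extends over $X^*$. Let
$\Phi$ be the map given by the line $\cE^0$. Its second fundamental form is the
second component of $\theta$, so it satisfies \eqref{eq-asym}. We do not need to
compare $\rho$ with $\rho_0$.

In a chart $W$, the preimage of $X^*$ has complement of codimension at least
two. So the period map is single-valued on it and extends to $W$. The first
component of its differential is a morphism between bundles of rank three which
is invertible in codimension one, hence everywhere. Thus $\Phi$ satisfies the
spacelike condition on all of $W$.

In particular $\Phi$ is an immersion, so $\rho$ is injective on each $G_W$.
Shrink $\Gamma$, by Selberg's lemma, until $\rho(\Gamma)$ is torsion-free. Then
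all kernels in \eqref{eq-local} are trivial, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm-A}}\label{sec-proof}

Let $X=X_\Gamma$ and $\Phi$ be as in Theorem \ref{thm-unif}, and put
$G=\Pi/\Gamma$.

\begin{prop}\label{prop-no-quadric}
No germ of a complex surface in $\tX$ is mapped by $\Phi$ into a smooth quadric
surface.
\end{prop}

\begin{proof}
We first show that no germ of a curve over $U$ is mapped into a line. By
\eqref{eq-asym}, such a curve is given by $x_2=c_2$, $x_3=c_3$, up to
renumbering. Continue it analytically to a point where $x_1=c_2$. There the
chart has coordinates $s=x_1+x_2$, $\zeta$ and $x_3$, with
$\zeta^3=(x_1-x_2)^2$. The curve becomes the cusp $\zeta^3=(s-2c_2)^2$, which
the immersion $\Phi$ cannot send into a line.

A quadric is covered by lines. So a germ as in the statement lies in a component
$M\subseteq X$ of the ramification divisor. Being a component of the fixed locus
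of an element of $G$, the surface $M$ is smooth. By analytic continuation,
$\Phi$ immerses a whole component of the preimage of $M$ into the quadric. The
rulings then define two transverse foliations locally on $M$. This unordered
pair is invariant under the stabiliser of $M$ in $G$.

Suppose that $M$ lies over some $E_c$. Then $M$ contains a point over $[1:1:1]$.
There $G_4$ acts on the tangent plane of $M$ by its reflection representation.
But $A_4$ preserves no pair of points of $\mP^1$.

Suppose that $M$ lies over $D$ or some $H_c$. Then $M$ contains a curve $R$ over
an exceptional divisor. This curve is a component of the fixed locus of an
automorphism of $M$ which acts on its normal bundle with order $12$. The square
of that automorphism preserves each of the two foliations, so their directions
along $R$ are its eigenlines. Hence $R$ is a leaf, its normal bundle in $M$ is
flat, and $R^2=0$. However, $R$ is contracted by the generically finite map from
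$M$ to its image in $\mP^3$, so $R^2<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Assertions (1) and (2) follow from Theorem \ref{thm-B}, Theorem \ref{thm-unif}
and Proposition \ref{prop-no-quadric}.

Assume that $X$ is homotopy equivalent to a closed locally symmetric manifold.
As $X$ is aspherical of real dimension six with hyperbolic fundamental group,
that manifold is real or complex hyperbolic. The first case is impossible,
because cocompact lattices in $\mathrm{SO}(6,1)$ are not K\"ahler groups
\cite{CT}. In the second case $X$ is itself a ball quotient, by Siu's rigidity
theorem \cite{Siu}.

The group $G$ then acts by isometries of the complex hyperbolic metric, so a
curve $C'\subseteq X$ over $C$ is totally geodesic for it. For such a curve in a
three-dimensional ball quotient, the normal bundle and the tangent bundle have
the same degree. On the other hand, \eqref{eq-filtration} gives
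\[
T_{C'}=\mathrm{Hom}(L_{00},\cV_{00}/L_{00}),\qquad
N_{C'/X}=\mathrm{Hom}(L_{00},L_{10}\oplus L_{01}).
\]
These formulae are unaffected by the shrinking of $\Gamma$, which is \'etale
over $C$. By \eqref{eq-angles} and \eqref{eq-degree},
\[
\deg T_{C'}=-\tfrac7{12}\deg(C'/C),\qquad\deg N_{C'/X}=-\tfrac13\deg(C'/C).
\]
This contradiction proves (3).
\end{proof}

Two problems are left open by our construction.

\begin{ques}
Is the sectional curvature of the metric $g$ on $X$ strictly negative? We have
excluded flat planes, but not single tangent planes satisfying \eqref{eq-flat}.
\end{ques}

\begin{ques}
Are there aspherical compact K\"ahler manifolds of every dimension $n\geq4$,
other than ball quotients, whose fundamental group is Anosov?
\end{ques}

\end{document}
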